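\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,parskip}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{alphatheorem}{Theorem}
\renewcommand\thealphatheorem{\Alph{alphatheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\cA{\mathcal{A}}
\newcommand\cC{\mathcal{C}}
\newcommand\cD{\mathcal{D}}
\newcommand\cM{\mathcal{M}}
\newcommand\cN{\mathcal{N}}
\newcommand\cO{\mathcal{O}}
\newcommand\CC{\mathbb{C}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\Db{\mathbf{D}^{\mathrm{b}}}
\newcommand\rH{\mathrm{H}}
\newcommand\tH{\widetilde{\mathrm{H}}}
\newcommand\HH{\mathrm{HH}}
\newcommand\id{\mathrm{id}}
\DeclareMathOperator\cone{cone}
\DeclareMathOperator\Der{Der}
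\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\RHom{RHom}
\DeclareMathOperator\Ind{Ind}
\DeclareMathOperator\ob{ob}
\DeclareMathOperator\Perf{Perf}
\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\Spl{Spl}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\tr{tr}

\title{Hilbert schemes and the geometricity of\\ noncommutative K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a smooth and proper dg category is a semiorthogonal component of the derived category of a smooth projective variety if and only if its integral noncommutative motive is a summand of the motive of such a variety. We apply this to the noncommutative deformations of a K3 surface which come from polarised deformations of its Hilbert schemes of points. As a result, in every dimension and for every polarisation type, the general polarised hyperk\"ahler variety of $\mathrm{K3}^{[n]}$-type is a moduli space of objects in a K3 category which is a semiorthogonal component of a smooth projective variety. This extends the relation between a cubic fourfold and its variety of lines, and it produces infinitely many 20-dimensional families of geometric K3 categories.
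\end{abstract}

\tableofcontents

\section{Introduction}
A Hilbert scheme of points on a surface can have more deformations than the surface itself, and the extra ones are explained by noncommutative geometry. Let $S$ be a smooth projective surface with exceptional structure sheaf. Krug and Sosna showed that the universal ideal sheaf embeds $\Db(S)$ into $\Db(S^{[n]})$ \cite{KS}. From this Belmans, Fu and Raedschelders deduced an isomorphism
\[
  \HH^2(S)\cong\rH^1(S^{[n]},\mathrm{T}_{S^{[n]}}),
\]
see \cite{BFR}, which explains a theorem of Hitchin \cite{Hit}. So the noncommutative deformations of $S$ can be found inside the derived categories of commutative varieties. In the terminology of Orlov \cite{Orl} they are \emph{geometric}.

For a K3 surface only half of this picture survives. The Hilbert scheme still has one extra deformation. But the functor given by the universal ideal sheaf is no longer full, and $\Db(S^{[n]})$ has no nontrivial semiorthogonal decomposition. Markman and Mehrotra constructed, conditionally on a conjecture about hyperholomorphic sheaves, a deformation of $\Db(S)$ along the deformations of $S^{[n]}$ \cite{MM}. In this paper we address the question whether such noncommutative K3 surfaces are geometric.

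This is a basic test case for Orlov's problem of deciding which smooth and proper dg categories are geometric \cite[question~4.4]{Orl}, see also \cite{Per26}. Positive answers are known for gluings of geometric categories \cite{Orl}, for Deligne--Mumford stacks in characteristic 0 \cite{BLS}, and for connective dg algebras \cite{RS}. Our first result reduces the problem, in complete generality, to an identity in a Grothendieck group.

\begin{alphatheorem}\label{thm:A}
For a smooth and proper dg category $\cA$ over a field the following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item $\cA$ is geometric.
\item The identity functor of $\cA$ factors through a geometric category.
\item The class $[\id_\cA]\in\mathrm{K}_0(\cA^{\mathrm{op}}\otimes\cA)$ is an integral linear combination of classes of functors which factor through geometric categories.
\item The noncommutative Chow motive of $\cA$, with integral coefficients, is a direct summand of that of a smooth projective variety.
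\end{enumerate}
\end{alphatheorem}

By a \emph{K3 category} we mean a smooth and proper dg category with Serre functor $[2]$ and with the Hochschild homology of a K3 surface. Twenty-dimensional families of geometric K3 categories are provided by cubic fourfolds, Gushel--Mukai varieties and Debarre--Voisin varieties \cite{Kuz,KP}. To our knowledge only finitely many such families were known. Moduli spaces of objects in the first two give locally complete families of polarised hyperk\"ahler varieties, but only for special polarisation types \cite{BLMNPS,PPZ}. Our main result removes this restriction.

\begin{alphatheorem}\label{thm:B}
Let $n\geq2$, and let $\mathfrak{M}$ be any irreducible component of the moduli space of polarised hyperk\"ahler varieties of $\mathrm{K3}^{[n]}$-type. There exist a variety $T$, a dominant morphism $T\to\mathfrak{M}$, $t\mapsto(M_t,h_t)$, a smooth projective family $\mathcal{Y}\to T$, and a $T$-linear admissible subcategory of $\Perf(\mathcal{Y})$ with the following property. For every $t\in T(\CC)$ the fibre
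\[
  \cA_t\subset\Db(\mathcal{Y}_t)
\]
is a K3 category, and $M_t$ is a moduli space of objects in $\cA_t$.
\end{alphatheorem}

The last phrase is made precise in Definition~\ref{def:moduli}. The expectation that $M_t$ is a moduli space in \emph{some} K3 category is well known \cite{BMS}. It is the subject of \cite{MM}, and of work by Li, Macr\`i, Perry, Stellari and Zhao which is reported in \cite{Zha}. The new content of Theorem~\ref{thm:B} is the embedding into $\Db(\mathcal{Y}_t)$. We include an unconditional construction of the categories that we need.

The categories of Theorem~\ref{thm:B} are genuinely noncommutative, and they do not reduce to a finite list of families.

\begin{alphatheorem}\label{thm:C}
For the families constructed in Theorem~\ref{thm:B} and very general $t$, the rational transcendental Hodge structure of $\cA_t$ is isomorphic to $h_t^\perp\subset\rH^2(M_t,\QQ)$. Hence $\cA_t$ depends on 20 moduli, it is not the derived category of a twisted K3 surface, and it determines the class of $(2n-2)h_t^2$ in $\QQ^\times/(\QQ^\times)^2$. In particular there are infinitely many distinct 20-dimensional families of geometric K3 categories.
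\end{alphatheorem}

We outline the proof of Theorem~\ref{thm:B}. Every component $\mathfrak{M}$ contains a Hilbert scheme $S^{[n]}$, and we deform $\Db(S)$ along with it to a category $\cA$. The universal object shows that $n[\id_\cA]$ factors through a variety, which is not enough to apply Theorem~\ref{thm:A}. We therefore use a second Hilbert scheme, of $m$ points on a Fourier--Mukai partner of $S$, to prove that the symmetric power $\Sym^m\cA$ is geometric. For a suitable $m$ the class $[\id_\cA]$ itself factors through $\Sym^m\cA$, up to a term which factors through a point.

Section~\ref{sec:prelim} collects the results that we quote. Theorem~\ref{thm:A} is proved in Section~\ref{sec:criterion}. In Section~\ref{sec:hilbert} we choose the two Hilbert schemes, and in Section~\ref{sec:deform} we construct $\cA$. Its symmetric power is studied in Section~\ref{sec:geometric}, where we prove Theorems~\ref{thm:B} and~\ref{thm:C}.

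\section{Preliminaries}\label{sec:prelim}

\paragraph{Conventions}
Dg categories are pretriangulated and idempotent complete, and functors between them are quasi-functors. Tensor products are derived, except when we work with explicit models. In Sections~\ref{sec:gluing} and~\ref{sec:criterion} the base field is arbitrary. Elsewhere we work over $\CC$.

\subsection{Geometric categories and gluing}\label{sec:gluing}
Functors between smooth and proper categories are the same as perfect bimodules, and a bimodule is perfect if and only if its values have finite-dimensional total cohomology \cite[lemma~2.8]{TV}. Morphisms of noncommutative Chow motives are the $\mathrm{K}_0$-classes of such bimodules.

A smooth and proper category is \emph{geometric} if it has a fully faithful functor to $\Db(Y)$ with $Y$ smooth and projective. The image is then admissible. We may take $Y$ connected and rational, by blowing up a projective space along $Y$. The twisted derived category of a smooth projective variety is geometric, because it is a component of the derived category of a Brauer--Severi scheme \cite{dJ,Ber}.

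Let $\cN$ be a bimodule between $\cC_1$ and $\cC_2$. The \emph{gluing} along $\cN$ is generated by $\cC_1$ and $\cC_2$, with $\Hom(c_1,c_2)=\cN(c_1,c_2)$ and $\Hom(c_2,c_1)=0$. For closed elements $t\in\cN(c_1,c_2)$ and $t'\in\cN(c_1',c_2')$ of degree 0, the complex $\Hom(\cone t,\cone t')$ is the homotopy fibre of
\begin{equation}\label{eq:gluing}
  \Hom(c_1,c_1')\oplus\Hom(c_2,c_2')\to\cN(c_1,c_2'),\qquad (f_1,f_2)\mapsto t'f_1-f_2t.
\end{equation}

\begin{theorem}[{Orlov \cite[\S4]{Orl}}]\label{thm:orlov}
The gluing of two geometric categories along a perfect bimodule is geometric.
\end{theorem}

In characteristic 0 the \emph{symmetric power} of $\cA=\Perf(A)$ is the equivariant category $\Sym^m\cA=\Perf(A^{\otimes m}\rtimes\mathfrak{S}_m)$. It is smooth and proper if $\cA$ is.

\subsection{Hilbert schemes of K3 surfaces}\label{sec:k3}
Let $S$ be a projective K3 surface. We write elements of the Mukai lattice $\tH(S,\ZZ)$ as $(r,\ell,s)$, with square $\ell^2-2rs$, so that $\chi(E,F)=-(v(E),v(F))$. Let $M=S^{[n]}$ with $n\geq2$. Then $\rH^2(M,\ZZ)=\rH^2(S,\ZZ)\oplus\ZZ\delta$, with $\delta^2=2-2n$.

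Let $\Phi\colon\Db(M)\to\Db(S)$ be the functor whose kernel is the universal ideal sheaf, and let $\Phi^!$ be its right adjoint. By Addington \cite{Add} and Markman--Mehrotra \cite[theorem~1.1(1)]{MM} there is an isomorphism of kernels
\begin{equation}\label{eq:monad}
  \Phi\circ\Phi^!\cong\bigoplus_{j=0}^{n-1}\id[2j].
\end{equation}
This does not depend on the conjecture mentioned in the introduction.

Fix $y\in M$. The complex $\Phi^!\Phi(\cO_y)$ has rank $2-2n$. Let $\alpha$ be the $\mu_{2n-2}$-gerbe of $(2n-2)$th roots of its determinant. Tensoring with the tautological root identifies $\Db(M)$ with $\Db(M,\alpha)$, and from now on $\Phi^!$ takes values in $\Db(M,\alpha)$. With this normalisation
\begin{equation}\label{eq:det}
  \det\Phi^!\Phi(\cO_y)\text{ is trivial.}
\end{equation}
The degree 2 component of the cohomological transform of $\Phi^!$ is a morphism of Hodge structures
\[
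  \theta\colon\tH(S,\QQ)\to\rH^2(M,\QQ),\qquad\theta(v(E))=\mathrm{c}_1(\Phi^!E).
\]
It kills $v=(1,0,1-n)$. On $v^\perp$ it is, up to sign, Mukai's isometry \cite{Yos}, which sends $(0,\ell,0)$ to $\pm\ell$ and $(1,0,n-1)$ to $\pm\delta$.

Now let $X=S^{[m]}$ with $m\geq 2$. By \cite{BKR,Hai} there is an equivalence
\[
  \mathrm{BKR}\colon\Db(X)\to\Sym^m\Db(S),
\]
which sends the point of a reduced subscheme to the structure sheaf of the corresponding orbit in $S^m$. An autoequivalence $g$ of $\Db(S)$ therefore induces an autoequivalence $g^{[m]}$ of $\Db(X)$. Put $\tH(X)=\QQ\oplus\rH^2(X,\QQ)\oplus\QQ=\tH(S,\QQ)\oplus\QQ\delta$, and
\[
  \exp(\lambda)(r,\ell,s)=\bigl(r,\ \ell+r\lambda,\ s+(\ell,\lambda)+r\lambda^2/2\bigr).
\]

\begin{theorem}[{Taelman \cite{Tae}, Beckmann \cite[\S7]{Bec}, Markman \cite[\S12]{Mar24}}]\label{thm:llv}
The subalgebra of $\rH^*(X,\QQ)$ generated by $\rH^2$ embeds linearly into $\Sym^m\tH(X)$, and the point class goes to a multiple of $(0,0,1)^m$. Every autoequivalence preserves this subspace, and acts on it up to sign through an isometry of $\tH(X)$. Tensoring with a line bundle $\lambda$ acts through $\exp(\lambda)$, and $g^{[m]}$ acts through
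\[
  \pm\exp(-\delta/2)\circ(g\oplus\id_{\QQ\delta})\circ\exp(\delta/2).
\]
\end{theorem}

The sign of $\delta$ in the last formula depends on the normalisation of $\mathrm{BKR}$ and will play no role.

\subsection{Obstructions and moduli of objects}\label{sec:obstructions}
Let $R$ be a power series ring over $\CC$ with maximal ideal $\mathfrak{m}$. Put $R_i=R/\mathfrak{m}^{i+1}$ and $J_i=\mathfrak{m}^{i+1}/\mathfrak{m}^{i+2}$. A subscript $i$ denotes reduction to $R_i$. We use the following standard facts.

\begin{enumerate}[label=(O\arabic*)]
\item Let $A$ be a dg algebra over $R$ or $R_{i+1}$. An object $Q\in\Perf(A_i)$ has an obstruction class $\ob(Q)\in\Ext^2(Q_0,Q_0)\otimes J_i$, which vanishes if and only if $Q$ extends over $R_{i+1}$. It is represented by the square of any lift of the differential of a graded free h-projective model, and it is compatible with linear functors \cite{Low}.
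\item For a perfect complex on a smooth projective family, or on a $\mu_N$-gerbe over one, the obstruction class of the determinant is the trace of the obstruction class \cite[\S3]{Tho00}.
\item There is a trace $\tr\colon\Ext^2(Q,Q)\to\HH_{-2}$, compatible with functors. For a smooth projective variety $Z$ we identify $\HH_{-2}(Z)$ with $\bigoplus_q\rH^{q+2}(Z,\Omega^q)$ by the Hochschild--Kostant--Rosenberg isomorphism twisted by $\sqrt{\mathrm{td}}$. Then Fourier--Mukai functors act by their cohomological transforms \cite[theorem~1.2]{MS}. The component of $\tr$ in $\rH^2(Z,\cO)$ is the usual trace, and $\tr(\eta\cdot\id_Q)=\eta\cup v(Q)$ for $\eta\in\rH^2(Z,\cO)$.
\end{enumerate}

An object is \emph{simple} if it has no negative self-extensions and only scalar endomorphisms. If $\cC$ is smooth and proper over $R$ or over a field, its simple objects form a $\mathbb{G}_{\mathrm{m}}$-gerbe over an algebraic space $\Spl(\cC)$, locally of finite type over the base \cite[\S3]{TV}.

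The diagonal of $\Spl(\cC)$ is an immersion. Indeed, take two families of simple objects. Near a point where they are isomorphic, their $\RHom$ is represented by a complex $\cO\to\cO^k\to\cdots$ starting in degree 0. There, the locus where the families agree is an open subscheme of the zero scheme of the first differential.

\begin{definition}\label{def:moduli}
A smooth projective variety $M$ is a \emph{moduli space of objects} in $\cC$ if it carries a twisted family of simple objects of $\cC$ whose classifying morphism $M\to\Spl(\cC)$ is an open immersion.
\end{definition}

\section{A criterion for geometricity}\label{sec:criterion}
Throughout this section $\cA$ is smooth and proper. The proof of Theorem~\ref{thm:A} uses Orlov's gluing theorem twice: once to form cones of functors, and once to turn a retraction into a fully faithful functor.

\begin{lemma}\label{lem:dense}
The endofunctors of $\cA$ which factor through a geometric category form a dense triangulated subcategory $\mathcal{F}\subset\Perf(\cA^{\mathrm{op}}\otimes\cA)$.
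\end{lemma}

\begin{proof}
Clearly $\mathcal{F}$ is closed under shifts. Let $H_j\colon\cA\to\cC_j$ and $G_j\colon\cC_j\to\cA$ be functors with $\cC_j$ geometric, and let $f\colon G_1H_1\to G_2H_2$ be a morphism. Let $\cD$ be the gluing along
\[
  \cN(c_1,c_2)=\Hom_\cA(G_1c_1,G_2c_2).
\]
It is geometric by Theorem~\ref{thm:orlov}. There is a functor $G\colon\cD\to\cA$ which restricts to $G_j$ on $\cC_j$ and is the identity on $\cN$.

Regard $H_1$ and $H_2$ as functors to $\cD$. Morphisms from $H_1$ to $H_2$ are computed by the Hochschild cohomology of $\cA$ with coefficients in $\Hom_\cD(H_1-,H_2-)$, and $G$ identifies this bimodule with $\Hom_\cA(G_1H_1-,G_2H_2-)$. So $f=G(\tilde f)$ for some $\tilde f\colon H_1\to H_2$. Then $\cone(f)=G\circ\cone(\tilde f)$ factors through $\cD$.

Finally, the functors $\Hom(a,-)\otimes b$ factor through the derived category of a point, and they generate $\Perf(\cA^{\mathrm{op}}\otimes\cA)$ up to direct summands. Hence $\mathcal{F}$ is dense.
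\end{proof}

\begin{proposition}\label{prop:retract}
Let $s\colon\cA\to\cD$ and $\pi\colon\cD\to\cA$ be functors with $\pi s\cong\id$. If $\cD$ is geometric, then so is $\cA$.
\end{proposition}

\begin{proof}
We use the model structure on dg categories of \cite{Tab}. Choose models in which $\cA$ is cofibrant, $s$ and $\pi$ are dg functors, and $\pi$ is a fibration. In particular $\pi$ is surjective on Hom complexes. After lifting a homotopy from $\pi s$ to $\id$ along $\pi$, we may assume that $\pi s=\id$ strictly. Put $\epsilon=s\pi$, and define a bimodule between two copies of $\cD$ by
\[
  \cN(x,y)=\Hom(x,\epsilon y)\times_{\Hom(\pi x,\pi y)}\Hom(\epsilon x,y).
\]
Both maps in the fibre product are given by $\pi$. They are surjective, so $\cN(x,y)$ has finite-dimensional cohomology. The gluing $\cD'$ along $\cN$ is therefore geometric.

For $a\in\cA$ we have $\epsilon sa=sa$, so there is a closed element $t_a=(\id,\id)\in\cN(sa,sa)$. For $f\colon a\to b$ both $t_b\,s(f)$ and $s(f)\,t_a$ equal $(s(f),s(f))$. Hence $a\mapsto\cone(t_a)$ is a dg functor $\cA\to\cD'$. We claim that it is fully faithful.

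Write $\Hom(sa,sb)=\Hom(a,b)\oplus I$, where $I$ is the kernel of $\pi$. Then $\epsilon$ acts as the projection onto the first summand, and $\cN(sa,sb)=\Hom(a,b)\oplus I\oplus I$. The map \eqref{eq:gluing} sends $(f_1,f_2)$ to $(f_1-\epsilon f_2,\ \epsilon f_1-f_2)$. In terms of these decompositions it is
\[
  \bigl((p_1,j_1),(p_2,j_2)\bigr)\mapsto(p_1-p_2,\ j_1,\ -j_2).
\]
This map is surjective, and its kernel is the diagonal copy of $\Hom(a,b)$. The claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
An admissible embedding and its adjoint show that (i) implies (iv). Every class in $\mathrm{K}_0$ is the class of an object, so (iv) implies (iii). By Thomason's theorem \cite[theorem~2.1]{Tho97}, an object belongs to a strictly full dense triangulated subcategory as soon as its class comes from the Grothendieck group of that subcategory. With Lemma~\ref{lem:dense} this shows that (iii) implies (ii). Finally (ii) implies (i) by Proposition~\ref{prop:retract}.
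\end{proof}

We will apply the criterion in the following form. The computation in the proof is the categorical version of Krug's formula for extensions of tautological objects \cite{Kru}.

\begin{corollary}\label{cor:root}
Assume that the base field has characteristic 0. Let $m\geq2$, and let $e,e'\in\cA$ be objects with $\chi(e',e)=1-m$. If $\Sym^m\cA$ is geometric, then so is $\cA$.
\end{corollary}

\begin{proof}
Define $H\colon\cA\to\Sym^m\cA$ by
\[
  H(a)=\Ind_{\mathfrak{S}_{m-1}}^{\mathfrak{S}_m}\bigl(a\boxtimes e^{\boxtimes(m-1)}\bigr).
\]
Define $G\colon\Sym^m\cA\to\cA$ by applying $\RHom(e',-)$ in the last $m-1$ factors and taking $\mathfrak{S}_{m-1}$-invariants. Put $V=\RHom(e',e)$. Separating the summands of $H(a)$ according to whether or not $a$ occupies the first factor, we find an isomorphism of functors
\[
  GH(a)\cong\bigl(\Sym^{m-1}V\otimes a\bigr)\oplus\bigl(\Sym^{m-2}V\otimes\RHom(e',a)\otimes e\bigr).
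\]
The second summand factors through a point. The Euler characteristic of $\Sym^{m-1}V$ is the coefficient of $z^{m-1}$ in $(1-z)^{-\chi(V)}=(1-z)^{m-1}$, which is $\pm1$. So condition (iii) of Theorem~\ref{thm:A} holds.
\end{proof}

\section{Two Hilbert schemes}\label{sec:hilbert}
We fix a component $\mathfrak{M}$ as in Theorem~\ref{thm:B}. Polarisations are taken to be primitive. The purpose of this section is to find a convenient point of $\mathfrak{M}$ from which to deform.

\subsection{A Hilbert scheme in every component}
\begin{lemma}\label{lem:ample}
There is a polarised K3 surface $(S,L)$ and an ample class $h\in\ZZ L\oplus\ZZ\delta$ on $S^{[n]}$ such that $(S^{[n]},h)\in\mathfrak{M}$.
\end{lemma}

\begin{proof}
Put $c=n-1$. Transport the polarisation of a member of $\mathfrak{M}$ to the cohomology of a Hilbert scheme. If $t$ is its divisibility, then $t$ divides $2c$, and the class has the form $t\ell-s\delta$ with $\ell$ in the K3 lattice and $\gcd(s,t)=1$. For $k\gg0$ choose $S$ with Picard group $\ZZ L$, where $L$ is ample and
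\[
  L^2=2d=\ell^2+4csk/t+2ck^2.
\]
Put $h=tL-(s+tk)\delta$. This class has the same square, the same divisibility and the same associated element of the discriminant group as $t\ell-s\delta$. By Eichler's criterion \cite[proposition~3.3]{GHS}, the two classes differ by an orientation-preserving isometry which is trivial on the discriminant group. Such an isometry is a monodromy operator, and polarised varieties whose polarisations correspond under parallel transport lie in the same component \cite[\S\S7, 9]{Mar11}. It remains to show that $h$ is ample.

Put $x=k+s/t$, so that $h=t(L-x\delta)$. Since $h^2>0$ we have $d>cx^2$. The class $L-\varepsilon\delta$ is ample for small $\varepsilon>0$. By \cite[theorem~12.1]{BM} the ample cone is cut out in the positive cone by hyperplanes $\rho^\perp$, where $\rho$ is an integral algebraic class with $\rho^2\geq-C$ and $C$ depends only on $n$.

Suppose that $h$ is not ample. Then such a class $\rho=pL-q\delta$ is orthogonal to $L-x'\delta$ for some $0<x'\leq x$. We may assume $p,q>0$, and then $dp=cqx'\leq cqx$. Together with $d>cx^2$ this gives $q>px$, and hence $q-px\geq1/t$. Therefore
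\[
  -\rho^2/2=cq^2-dp^2\geq cq(q-px)\geq cx/t,
\]
which is impossible for $k\gg0$.
\end{proof}

Consider the lattice
\[
  \Lambda=\{a\in\tH(S,\ZZ)\mid\theta(a)\in\QQ h\}\subset\ZZ\oplus\ZZ L\oplus\ZZ.
\]
It is primitive and positive definite of rank 2, and it does not change when we deform $(S,L)$. The next lemma uses this freedom to produce the second Hilbert scheme.

\begin{lemma}\label{lem:second}
In Lemma~\ref{lem:ample} we can choose $(S,L)$ such that for some $m\geq2$ the following hold.
\begin{enumerate}[label=(\roman*)]
\item There are $e,e'\in\Lambda$ with $(e',e)=m-1$.
\item There are a projective K3 surface $S'$ and an equivalence $\Db(S')\cong\Db(S)$ which takes $(1,0,1-m)$ to a vector $w\in\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Smith normal form, the set of values of the bilinear form on $\Lambda$ is an ideal $g\ZZ$. The map $a\mapsto a^2/g$ is a linear form on $\Lambda/2\Lambda$, so it has a nonzero kernel. Hence there is a primitive $w\in\Lambda$ with $w^2\in2g\ZZ$. Define $m$ by $w^2=2m-2$. Then (i) holds.

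Write $w=(r',jL,s')$. As $w$ is primitive, the equation
\begin{equation}\label{eq:linear}
  jk-rs'-r's=-1
\end{equation}
has integral solutions $(r,k,s)$. The left-hand side is the pairing of $w$ with $(r,kL/2d,s)$, a vector of square $(k^2-4drs)/2d$. The complement of $w$ in $\QQ\oplus\QQ L\oplus\QQ$ is indefinite. So $k^2-4drs$ takes arbitrarily large values on the solutions of \eqref{eq:linear}.

For each solution with $k^2>4drs$ consider the hyperbolic lattice with basis $L,\ell$, where $(L,\ell)=k$ and $\ell^2=2rs$. It is the Picard lattice of the very general member of a divisor in the moduli space of quasi-polarised K3 surfaces of degree $2d$. We obtain infinitely many divisors in this way. One of them meets the nonempty Zariski open set on which $L$ and $h$ are ample, and we choose $S$ in the intersection.

Now $u=(r,\ell,s)$ is an algebraic isotropic vector with $(u,w)=-1$. The isotropic vectors $w+(m-1)u$ and $u$ span a hyperbolic plane, whose complement is the second cohomology of a projective K3 surface $S'$. This gives a Hodge isometry $\tH(S',\ZZ)\cong\tH(S,\ZZ)$ which takes $(1,0,1-m)$ to $w$. After possibly changing its sign on $\rH^2(S',\ZZ)$, it is induced by an equivalence \cite[\S10.2]{Huy}.
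\end{proof}

We fix these choices for the rest of the paper, and we identify $\Db(S')$ with $\Db(S)$.

\subsection{Point objects in the symmetric power}\label{sec:points}
In this subsection Mukai vectors are written on $S'$, so that $w=(1,0,1-m)$. Let $X=S'^{[m]}$, and let $\mathrm{ST}$ be the spherical twist in $\cO_{S'}$. We will use the equivalence
\[
  \Psi=\mathrm{BKR}\circ(-\otimes\cO(\delta))\circ\mathrm{ST}^{[m]}\colon\Db(X)\to\Sym^m\Db(S').
\]
Related equivalences are used in \cite{Mar24,Zha}. Put $P_x=\Psi(\cO_x)$. The underlying complex on $S'^m$ has a Mukai vector $p\in\tH(S',\QQ)^{\otimes m}$, which is symmetric and independent of $x$. We encode it in the polynomial
\[
  F(a)=(p,a^{\otimes m}),\qquad a\in\tH(S',\CC).
\]

\begin{proposition}\label{prop:invariant}
We have $F(a)=\varphi\bigl((a,w),(a,a)\bigr)$ for a polynomial $\varphi$ in two variables with $\partial_1\varphi\neq0$.
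\end{proposition}

\begin{proof}
The twist $\mathrm{ST}$ sends $(0,0,1)$ to $(-1,0,0)$. By Theorem~\ref{thm:llv} the class of $\mathrm{ST}^{[m]}(\cO_x)\otimes\cO(\delta)$ is a multiple of the $m$th power of
\[
  \exp(-\delta/2)\exp(\delta)(1,0,0)=\exp(-\delta/2)(w+\delta).
\]
By the same theorem, $g^{[m]}$ fixes this class up to sign whenever the autoequivalence $g$ fixes $w$. In that case $g^{\otimes m}p=\pm p$.

Let $G\subset\mathrm{O}(\tH(S',\CC))$ be the algebraic group of isometries which fix $p$ up to sign. Choose a primitive polarisation $L'$ on $S'$, and put $W=L'^\perp\subset\rH^2(S',\CC)$. The functor $\Psi$ is defined in smooth projective families, so $p$ is invariant under polarised parallel transport. The polarised monodromy group is arithmetic, so $G$ contains $\mathrm{SO}(W)$.

For every large $k$ there is a polarised deformation of $S'$ with a line bundle $\ell$ such that $\ell^2=2m-4$ and $(\ell,L')=k$. Its Mukai vector $z=(1,\ell,m-1)$ is orthogonal to $w$, but not to $W$. The spherical twist in $\ell$ acts as the reflection in $z$, so this reflection lies in $G$. Identify $\mathfrak{so}$ with $\bigwedge^2$. The Lie algebra of $G$ contains $\bigwedge^2W$ and its conjugate by the reflection. As $W$ is an irreducible $\mathrm{SO}(W)$-module, it also contains $W\wedge z$. Two values of $k$ give vectors $z_1,z_2$ which together with $W$ span $w^\perp$, and $\bigwedge^2W$, $W\wedge z_1$ and $W\wedge z_2$ generate $\mathfrak{so}(w^\perp)$. So $F$ is invariant under $\mathrm{SO}(w^\perp)$, and is therefore a polynomial in $(a,w)$ and $(a,a)$.

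Finally, $F(0,0,1)$ is up to sign the rank of $P_x$. The functors $\mathrm{BKR}$ and $-\otimes\cO(\delta)$ preserve ranks, and $\mathrm{ST}$ sends a point to a shifted ideal sheaf. Taking $x$ reduced, we see that this rank is $\pm m!$. Since $(0,0,1)$ is isotropic and $F$ is homogeneous of positive degree, $F$ is not a polynomial in $(a,a)$ alone.
\end{proof}

\section{Deforming the surface with its Hilbert scheme}\label{sec:deform}
Let $M=S^{[n]}$, and let $\cM\to\Spec R$ be the universal deformation of $(M,h)$. Here $R$ is a power series ring in 20 variables, and $\cM$ is smooth and projective over $R$. The gerbe $\alpha$ extends to $\cM$ by proper base change. The category $\Perf(\cM,\alpha)$ is smooth and proper over $R$, being a component of the category of perfect complexes on a Brauer--Severi scheme.

\begin{lemma}\label{lem:det}
Let $Q\in\Perf(\cM_i,\alpha)$ with $\mathrm{c}_1(Q_0)\in\QQ h$. Then the trace of $\ob(Q)$ in $\rH^2(M,\cO)\otimes J_i$ is zero.
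\end{lemma}

\begin{proof}
Some positive power of $\det Q$ descends to $\cM_i$ and reduces to a power of $h$ on $M$. Since $\rH^1(M,\cO)=0$, it is isomorphic to that power of $h$ on $\cM_i$, so it extends to $\cM_{i+1}$. Obstruction classes of line bundles are additive, so we conclude by (O2).
\end{proof}

\subsection{Construction of the category}
Following Markman and Mehrotra \cite{MM}, we recover $\Db(S)$ from the adjunction between $\Phi$ and $\Phi^!$, and deform it along with $M$. In the language of dg algebras this is a problem with a one-dimensional obstruction space.

\begin{proposition}\label{prop:family}
There are a smooth and proper category $\cA$ over $R$ and an $R$-linear functor $\Phi\colon\Perf(\cM,\alpha)\to\cA$ which reduce to $\Db(S)$ and to the functor $\Phi$ of Section~\ref{sec:k3}. Every geometric fibre of $\cA$ is a K3 category.
\end{proposition}

\begin{proof}
\emph{Step 1: the obstruction space.}
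Write $\Perf(\cM,\alpha)=\Perf(B)$, with $B$ a semi-free dg $R$-algebra. The counit $\Phi\Phi^!\to\id$ is nonzero, whilst $\HH^{<0}(S)=0$ and $\HH^0(S)=\CC$. So by \eqref{eq:monad} the counit is split surjective, and $\Phi$ sends a generator to a generator. We can therefore find a semi-free extension
\[
  B_0\to A_0=B_0\langle x_1,x_2,\ldots\rangle
\]
such that $\Db(S)=\Perf(A_0)$, the functor $\Phi$ is $-\otimes_{B_0}A_0$, and $\Phi^!$ is restriction of scalars.

Let $\Omega$ be the kernel of the multiplication $A_0\otimes_{B_0}A_0\to A_0$. It is a semi-free bimodule, and it represents derivations which vanish on $B_0$. By \eqref{eq:monad} it is quasi-isomorphic to $\bigoplus_{j=1}^{n-1}A_0[2j]$. Hence
\begin{equation}\label{eq:der}
  \rH^2\Der_{B_0}(A_0,A_0)=\bigoplus_{j=1}^{n-1}\HH^{2-2j}(S)=\CC.
\end{equation}

\emph{Step 2: a trace detects the obstruction.}
Let $N$ be a semi-free $B$-module which represents the twisted structure sheaf of a section of $\cM$ through $y$. A derivation $D$ as in \eqref{eq:der} is an endomorphism of the $B_0$-bimodule $A_0$. So it induces an endomorphism $1\otimes D$ of $N_0\otimes_{B_0}A_0=\Phi^!\Phi(\cO_y)$. Taking its trace gives a linear map
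\[
  \tau\colon\rH^2\Der_{B_0}(A_0,A_0)\to\rH^2(M,\cO).
\]
We claim that $\tau$ is injective. Regard a nonzero $\zeta\in\rH^2(M,\cO)$ as a morphism of bimodules $B_0\to B_0[2]$. Consider
\[
  \Omega\to A_0\otimes_{B_0}B_0\otimes_{B_0}A_0\xrightarrow{1\otimes\zeta\otimes1}A_0\otimes_{B_0}A_0[2]\to A_0[2].
\]
The corresponding derivation $D$ is obtained by precomposing with $a\mapsto1\otimes a-a\otimes1$. So in the derived category of $B_0$-bimodules, $D$ is the difference of the left and right actions of $\zeta$ on $A_0$. Therefore
\[
  1\otimes D=\Phi^!\Phi(\zeta\cdot\id_{\cO_y})-\zeta\cdot\id.
\]
The first term is zero, because $\zeta$ vanishes near $y$. The second has trace $\pm(2n-2)\zeta$. So $\tau\neq0$, and the claim follows from \eqref{eq:der}.

\emph{Step 3: lifting the differential.}
Let $A_i=B_i\langle x_1,x_2,\ldots\rangle$ as a graded algebra. Suppose that it carries a differential which extends that of $B_i$ and lifts that of $A_0$. Lifting its values on the generators gives a derivation $\tilde d$ of $A_{i+1}$ which extends the differential of $B_{i+1}$. Then $D=\tilde d^{\,2}$ is a cocycle of degree 2 in $\Der_{B_0}(A_0,A_0)\otimes J_i$.

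The derivation $\tilde d$ also lifts the differential of the $B_i$-module $N\otimes_BA_i$, and the square of this lift is $1\otimes D$. This module is graded free. It is h-projective and perfect, because its reduction $\Phi^!\Phi(\cO_y)$ is. So by (O1) its obstruction class is $1\otimes D$. By \eqref{eq:det} and Lemma~\ref{lem:det} we get $\tau(D)=0$. By Step 2 the cocycle $D$ is a coboundary, and we can correct $\tilde d$ to a differential on $A_{i+1}$.

\emph{Step 4: the limit.}
Put $A=\varprojlim A_i$, $\cA=\Perf(A)$ and $\Phi=-\otimes_BA$. As a complex of $R$-modules, $A$ is derived complete with reduction $A_0$. Since $A_0$ has finite-dimensional cohomology, $A$ is perfect over $R$. Since $B$ is smooth, $A\otimes_BA$ is a perfect $A$-bimodule, and restriction of scalars gives a right adjoint $\Phi^!\colon\cA\to\Perf(\cM,\alpha)$.

Let $U$ and $V$ be $A$-bimodules which are perfect over $R$, and whose reductions are sums of even shifts of $A_0$. The complex $\RHom(U,V)$ is derived complete. Its reduction $\RHom(U_0,V_0)$ has finite-dimensional cohomology in even degrees only, because $\HH^{\mathrm{odd}}(S)=0$. So every morphism $U_0\to V_0$ lifts, and by Nakayama's lemma a lift of an isomorphism is an isomorphism. This gives
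\[
  A\otimes_BA\cong\bigoplus_{j=0}^{n-1}A[2j],\qquad\RHom_R(A,R)\cong A[2].
\]
By the first isomorphism $A$ is smooth, and by the second the Serre functor is $[2]$. The Hochschild complex of $A$ over $R$ is perfect, and its reduction has cohomology in even degrees only. So its cohomology is free, with the same ranks as for $S$.
\end{proof}

\subsection{Objects in the deformed category}
\begin{proposition}\label{prop:open}
The kernel of $\Phi$ is a twisted family of simple objects, and it defines an open immersion $\cM\to\Spl(\cA)$.
\end{proposition}

\begin{proof}
On the closed fibre this is the usual description of the Hilbert scheme as a moduli space of ideal sheaves. An open subset of $\cM$ which contains $M$ is all of $\cM$. So all members of the family are simple. Moreover the classifying morphism is \'etale, by the fibrewise criterion of flatness.

The fibre product $\cM\times_{\Spl(\cA)}\cM$ is a subscheme of $\cM\times_R\cM$ in which the diagonal is open. Let $Z$ be the complement of the diagonal in it. If $Z$ is nonempty, its closure in $\cM\times_R\cM$ contains a closed point $(y_1,y_2)$ of $M\times M$. By semicontinuity there is a nonzero map between the two ideal sheaves, so $y_1=y_2$. This point lies in the fibre product, in which $Z$ is closed. Hence it lies in $Z$, a contradiction. So the classifying morphism is an \'etale monomorphism.
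\end{proof}

The next lemma takes the place of a semiregularity theorem. It adapts the argument of Mukai and Artamkin \cite{Muk,Art}, with the determinant computed on the Hilbert scheme instead of on the surface.

\begin{lemma}\label{lem:trace}
Let $Q\in\cA_i$ with $v(Q_0)\in\Lambda$. Then $\tr(\ob(Q))=0$ in $\HH_{-2}(S)\otimes J_i$.
\end{lemma}

\begin{proof}
We have $\mathrm{c}_1(\Phi^!Q_0)=\theta(v(Q_0))\in\QQ h$. By Lemma~\ref{lem:det} the class $\ob(\Phi^!Q)=\Phi^!(\ob(Q))$ has trace zero in $\rH^2(M,\cO)\otimes J_i$. By (O3) this trace is $\theta(\tr(\ob(Q)))$. Finally, $\theta$ is injective on $\HH_{-2}(S)=\rH^2(S,\cO)\subset v^\perp\otimes\CC$.
\end{proof}

\begin{corollary}\label{cor:objects}
Every vector of $\Lambda$ has the form $v(e_0)$ for an object $e\in\cA$.
\end{corollary}

\begin{proof}
It suffices to treat primitive vectors. Such a vector has positive square, so it is the Mukai vector of a simple object $e_0$ by \cite{Yos} or \cite[theorem~2.15]{BM}. By Serre duality the trace is injective on $\Ext^2(e_0,e_0)$. By Lemma~\ref{lem:trace} the object therefore extends compatibly over all $R_i$. This gives an $R$-point of $\Spl(\cA)$. It comes from an object of $\cA$, because the Brauer group of $R$ is trivial.
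\end{proof}

\section{Geometricity of the deformation}\label{sec:geometric}
Let $K$ be an algebraic closure of the fraction field of $R$. We now study the deformation $\cC=\Sym^m\cA$ of $\Db(X)$. That symmetric powers of K3 categories should be commutative is predicted in \cite[speculation~1.1]{Zha}. For the symmetric square of the K3 category of a cubic fourfold this is a theorem of Kemboi and Segal \cite{KeS}.

\subsection{The point objects are unobstructed}
Because $\Psi$ is an equivalence, the objects $P_x$ identify $X$ with an open subspace of $\Spl(\cC_0)$.

\begin{proposition}\label{prop:smooth}
The space $\Spl(\cC)$ is smooth over $R$ along $X$.
\end{proposition}

\begin{proof}
Let $U\subset\Spl(\cC)$ be an open subspace with closed fibre $X$. We assume that $U_i$ is smooth over $R_i$, and we prove that $U_{i+1}$ is smooth over $R_{i+1}$.

\emph{Step 1: the obstruction is a bivector field.}
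Let $W_i\to U_i$ be \'etale, with $W_i$ affine and carrying a universal object. Choose a smooth lift $W_{i+1}$. The relative $\mathcal{E}xt^j$ of the family of skyscraper sheaves is $\bigwedge^j\mathrm{T}_X$. So the obstruction to extending the universal object over $W_{i+1}$ is a section of $\bigwedge^2\mathrm{T}_X\otimes J_i$ over $W_0$. Any two smooth lifts are isomorphic, and any two universal objects are locally isomorphic. Hence these sections glue to
\[
  o\in\rH^0(X,\textstyle\bigwedge^2\mathrm{T}_X)\otimes J_i.
\]
By restricting to an $R_{i+1}$-point of $W_{i+1}$ we see that $o(x)=\ob(P)$ for some deformation $P\in\cC_i$ of $P_x$.

If $o=0$, we obtain morphisms $W_{i+1}\to U_{i+1}$. They are \'etale by the fibrewise criterion of flatness, so $U_{i+1}$ is smooth. It remains to prove that $o=0$.

\emph{Step 2: a test functor.}
The map $a\mapsto((a,w),(a,a))$ from $\Lambda\otimes\CC$ to $\CC^2$ is dominant. So by Proposition~\ref{prop:invariant} there is a vector $b\in\Lambda$ at which $\partial_1\varphi$ takes a nonzero value $\varphi_1$. Let $\varphi_2$ be the value of $\partial_2\varphi$ at $b$. By Corollary~\ref{cor:objects} there is an $e\in\cA$ with $v(e_0)=b$. Let
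\[
  C\colon\cC\to\cA
\]
be the $R$-linear functor which forgets the equivariant structure and applies $\RHom(e,-)$ in the last $m-1$ factors. On $\tH(S',\CC)^{\otimes m}$ it acts by contraction with $(-b)^{\otimes(m-1)}$. So it sends a symmetric tensor to $\pm1/m$ times the gradient at $b$ of the associated polynomial. In particular
\begin{equation}\label{eq:class}
  v(C(P_x))=\pm\tfrac1m(\varphi_1w+2\varphi_2b)\in\Lambda.
\end{equation}

\emph{Step 3: the test functor detects bivector fields.}
Let $\bar\sigma$ generate $\rH^2(S',\cO)$, and put $\eta=\sum_j\mathrm{pr}_j^*\bar\sigma\in\rH^2(S'^m,\cO)$. This class is $\mathfrak{S}_m$-invariant, so it acts on the family $(P_x)_{x\in X}$. It thus defines a section $\bar\eta$ of $\bigwedge^2\mathrm{T}_X$ with $\bar\eta(x)=\eta\cdot\id_{P_x}$.

Let $\nu$ be cup product with $\bar\sigma$ on $\tH(S',\CC)$. It is skew for the Mukai pairing, and $\nu(w)=\bar\sigma$. The polynomial associated to $\eta\cup p$ is therefore
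\[
  (\eta\cup p,a^{\otimes m})=-\mathrm{d}F_a(\nu a)=\partial_1\varphi\bigl((a,w),(a,a)\bigr)\cdot(a,\bar\sigma).
\]
Since $(b,\bar\sigma)=0$, its gradient at $b$ is $\varphi_1\bar\sigma$. By (O3) we get
\begin{equation}\label{eq:nonzero}
  \tr\bigl(C(\bar\eta(x))\bigr)=\pm\tfrac1m\varphi_1\bar\sigma\neq0.
\end{equation}

\emph{Step 4: conclusion.}
As $X$ is hyperk\"ahler, $\rH^0(X,\bigwedge^2\mathrm{T}_X)$ is one-dimensional. By \eqref{eq:nonzero} it is spanned by $\bar\eta$, so $o=\bar\eta\otimes\gamma$ for some $\gamma\in J_i$. By \eqref{eq:class} and Lemma~\ref{lem:trace},
\[
  0=\tr\bigl(\ob(C(P))\bigr)=\tr\bigl(C(\bar\eta(x))\bigr)\otimes\gamma.
\]
Hence $\gamma=0$.
\end{proof}

\subsection{Algebraisation}
Proposition~\ref{prop:smooth} gives a formal deformation of $X$, but no ample class on $X$ need extend to it. We get around this by using that $\Spl(\cC)$ is algebraic, in the spirit of \cite{TV2}.

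\begin{proposition}\label{prop:sym}
The category $\cC_K=\Sym^m\cA_K$ is geometric.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:smooth} there is a connected open subspace $U\subset\Spl(\cC)$ which is smooth of finite type over $R$ and has closed fibre $X$. It is integral, but possibly not separated. We first construct a morphism to $U$ from a projective $R$-scheme.

Choose a dense affine open subscheme of $U$, and compactify it to an integral projective $R$-scheme $Y'$. Let $\Gamma\subset U\times_RY'$ be the closure of the graph. Then $\Gamma\to U$ is proper and birational. By flattening \cite{RG} and resolution of singularities \cite{Hir}, we may assume after blowing up that $Y'$ is regular and that $\Gamma\to Y'$ is flat.

The space $\Gamma\times_{Y'}\Gamma$ is flat over $Y'$, and its generic fibre is a single reduced point, so it is integral. The diagonal of $\Gamma\to Y'$ is dominant, and it is an immersion by Section~\ref{sec:obstructions}. So it is an open immersion. Hence $\Gamma\to Y'$ is \'etale, and $\Gamma$ is regular.

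The closed fibre $\Gamma_0$ is proper, since it is proper over $X$. So $\Gamma_0\to Y'_0$ is finite \'etale. As $Y'$ is proper over the complete local ring $R$, this cover extends to a finite \'etale cover $Y\to Y'$. The \'etale sheaf on $Y$ represented by $\Gamma\times_{Y'}Y$ has a tautological section over $Y_0=\Gamma_0$, and this section extends to $Y$ by proper base change \cite[expos\'e~XII]{SGA4}. We obtain an \'etale morphism $Y\to\Gamma$ which is an isomorphism on closed fibres. Let $f\colon Y\to U$ be the composition. The scheme $Y$ is regular and projective over $R$.

Let $Q$ be a perfect complex on $U$. Since $Q\otimes_R\CC$ is supported on the closed fibre, its pullbacks to $Y$ and to $\Gamma$ have the same cohomology. The derived pushforward of $\cO_\Gamma$ is $\cO_U$, because $\Gamma\to U$ is a proper birational morphism of regular spaces in characteristic 0. Therefore
\begin{equation}\label{eq:compare}
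  \mathrm{R}\Gamma(Y,f^*Q)\otimes_R\CC\cong\mathrm{R}\Gamma(X,Q|_X).
\end{equation}

Let $\mathcal{P}$ be the twisted universal object on $U$. We get an $R$-linear functor
\[
  \cC\to\Perf(Y,\beta),\qquad c\mapsto f^*\RHom(\mathcal{P},c),
\]
for some $\beta\in\rH^2(Y,\mathbb{G}_{\mathrm{m}})$. On Hom complexes it is a map of perfect complexes of $R$-modules. By \eqref{eq:compare}, its reduction is the map induced by the functor $\RHom(\mathcal{P}|_X,-)\colon\cC_0\to\Db(X)$. This functor is $\Psi^{-1}$ up to a shift and a line bundle, so it is an equivalence. By Nakayama's lemma $\cC\to\Perf(Y,\beta)$ is fully faithful.

After base change, $\cC_K$ embeds into a twisted derived category of the smooth projective $K$-scheme $Y_K$. Hence it is geometric.
\end{proof}

\subsection{Proofs of the main results}
\begin{proof}[Proof of Theorem~\ref{thm:B}]
By Lemma~\ref{lem:second}(i) and Corollary~\ref{cor:objects} there are objects $e,e'\in\cA$ with $\chi(e_0',e_0)=1-m$. The complex $\RHom(e',e)$ is perfect over $R$, so $\chi(e'_K,e_K)=1-m$ as well. By Proposition~\ref{prop:sym} and Corollary~\ref{cor:root}, the category $\cA_K$ is an admissible subcategory of $\Db(Z)$ for a smooth projective $K$-variety $Z$. It is a K3 category by Proposition~\ref{prop:family}, and $\cM_K$ is a moduli space of objects in it by Proposition~\ref{prop:open}.

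Now we spread out. The variety $Z$, the projection kernels of the semiorthogonal decomposition, the polarised variety $\cM_K$ and the twisted universal family are defined over a finitely generated $\CC$-subalgebra of $K$. Let $T$ be its spectrum. After enlarging the subalgebra, the isomorphism of the Serre functor with $[2]$ and the open immersion into the space of simple objects are defined over $T$, and the Hochschild homology is free. So every closed fibre has the required properties. The morphism $T\to\mathfrak{M}$ is dominant, because $\cM$ is the universal deformation of a point of $\mathfrak{M}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
As $\cA_t$ is geometric, its topological K-theory carries a polarisable Hodge structure of weight 2, with graded pieces $\HH_2$, $\HH_0$ and $\HH_{-2}$. This Hodge structure and its Euler form depend only on $\cA_t$ \cite{Per}. Let $\mathrm{T}(\cA_t)$ be the smallest rational Hodge substructure whose complexification contains $\HH_2$. It is irreducible, and the Euler form on it is nonzero.

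The functor $\Phi^!$ and the twisted Chern character give a morphism of Hodge structures $\mathrm{T}(\cA_t)\to\rH^2(M_t,\QQ)$. The induced map $\HH_{-2}\to\rH^2(\cO)$ is nonzero over the closed point of $\Spec R$, where it is $\theta$. So it is nonzero over $K$, and hence for general $t$. For very general $t$ the Hodge structure $h_t^\perp$ is irreducible, with only scalar endomorphisms. Hence $\mathrm{T}(\cA_t)\cong h_t^\perp$, and the two quadratic forms are proportional.

In particular $\cA_t$ determines the period of $M_t$ up to countably many choices. The rank of $\mathrm{T}(\cA_t)$ is 22, whereas for a twisted projective K3 surface it is at most 21. Since 22 is even, rescaling the form does not change its discriminant modulo squares. Up to sign this discriminant is $(2n-2)h_t^2$, which takes infinitely many values in $\QQ^\times/(\QQ^\times)^2$ as $\mathfrak{M}$ varies.
\end{proof}

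\begin{remark}
Theorem~\ref{thm:B} concerns a dense open subset of $\mathfrak{M}$, and we make no claim about the remaining members. The varieties $\mathcal{Y}_t$ can be chosen to be rational. However, the use of Thomason's theorem gives no bound on their dimension, and we do not know whether they can be chosen to be Fano, as they are in the classical examples.
\end{remark}

\end{document}
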